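# Quantum ergodicity and a sharp localization transition on Kirchhoff quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study high-energy eigenfunctions of Schrödinger operators on large, locally tree-like expanders with Kirchhoff vertex conditions and rationally independent edge lengths. Their behaviour is decided by an explicit weighted count of non-backtracking paths, which depends only on the combinatorial graph. If the count grows exponentially, the eigenfunctions equidistribute. This is always the case when all degrees are at least 3. If the count decays exponentially, typical eigenfunctions lie under an exponentially decaying, summable landscape function, uniformly in the size of the graph. This proves the quantum ergodicity predicted by Gnutzmann, Keating and Piotet for leafless Kirchhoff expanders with few short cycles, and disproves their spectral gap criterion in general.

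## 1. Introduction

Harrell and Maltsev [1] ask how the structure of a metric graph governs the eigenfunctions of $-d^2/dx^2+V$. They construct landscape functions, that is, pointwise majorants of eigenfunctions, at energies below or comparable to $V$. They also show by examples that at high energy the vertices obstruct such bounds. This paper treats the high-energy regime.

### Previous results

On a fixed graph with generic lengths, some high-energy eigenfunctions concentrate on single cycles, and equidistribution fails (Colin de Verdière [2]). The meaningful question therefore concerns typical eigenfunctions of large graphs. Gnutzmann, Keating and Piotet [3] formulated it for incommensurate lengths. From a field-theoretic calculation they conjectured that quantum ergodicity holds whenever $N\Delta\to\infty$, where $N$ is the number of edges and $\Delta$ is the spectral gap of the associated classical Markov chain. Kameni and Schubert [4] call quantum ergodicity one of the main open questions of the area.

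The rigorous results are the following.

- Kirchhoff star graphs are not quantum ergodic [5].
- Quantum ergodicity holds for scattering matrices built from interval maps [6], and on regular expanders with few short cycles when the vertex conditions forbid back-scattering [7]. Neither result covers Kirchhoff conditions.
- For Kirchhoff conditions it is known in bounded energy windows: for equilateral regular graphs [8], and under moment assumptions on the Green function of the limiting tree [9]. These assumptions have been verified for periodic lengths and weak random perturbations of them. See [10, 11] for discrete graphs.

At high energy, incommensurate lengths act as independent *uniform* phases, so there is no weak-disorder parameter. To my knowledge, no sequence of Kirchhoff graphs with branching and incommensurate lengths was known to be quantum ergodic in the sense of [3].

For the discrete Anderson model, Aizenman and Warzel [12] found nearly complementary criteria for the two phases on a regular tree. Mobility edges have since been established for large degree, on trees [13] and on random regular graphs [14]. Scattering networks localize at strong disorder [15], and Chalker and Siak [16] analysed a related random-phase tree model in the physics literature.

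### Setting

Throughout, $G=G_n$ are finite connected simple graphs with $N=N_n\to\infty$ edges and degrees $d_v\le D$. Vertices of degree 2 are invisible to Kirchhoff conditions, and we assume there are none. Leaves are allowed. The $G_n$ are **expanders**: every set $X$ of at most half the vertices has at least $c_0|X|$ boundary edges.

The metric graph $\Gamma=\Gamma_n$ has rationally independent edge lengths $\ell_e\in[\ell_-,\ell_+]\subset(0,\infty)$ and carries an arbitrary real potential $V_n\in L^1(\Gamma_n)$. Let $(\psi_j)$ be an orthonormal eigenbasis of $-d^2/dx^2+V_n$ with Kirchhoff conditions, ordered by eigenvalue. Write $\operatorname{Av}_jx_j=\limsup_{I\to\infty}I^{-1}\sum_{j\le I}x_j$, and set

$$\operatorname{Var}(\Gamma)=\sup_{-1\le\chi\le1}\ \operatorname{Av}_j\Big(\int_\Gamma\chi|\psi_j|^2-\frac1{|\Gamma|}\int_\Gamma\chi\Big)^2 .$$

The sequence is **quantum ergodic** if $\operatorname{Var}(\Gamma_n)\to0$. As in [3], the high-energy limit is taken first.

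We use two sparsity conditions.

**(T)** For each $R$, the proportion of vertices whose $R$-ball is not a tree tends to 0.

**(S)** For all $K,\eta>0$ and all large $n$, every set of $m\le K\log N$ vertices spans at most $(1+\eta)m$ edges.

Random regular graphs of degree at least 3 are expanders and satisfy both with high probability (see [21, §4.6]). Both also hold if $\operatorname{girth}(G_n)/\log\log N\to\infty$, by the Moore bound [22].

A **bond** $b$ is an oriented edge, from $b^-$ to $b^+$, with reversal $\bar b$. Write $b\to c$ if $c^-=b^+$ and $c\ne\bar b$. With $K_0$ the modified Bessel function, put

$$w(d)=\frac4{\pi^2}\int_0^\infty K_0(t)^2e^{-(d-2)t}\,dt .$$

A non-backtracking path $b_0\to\dots\to b_L$ has length $L$ and **weight** $\prod_{i=1}^Lw(d_{b_i^-})$. A bond is **live** if it starts an infinite non-backtracking path, and **dead** otherwise. In the next two conditions, $L_0$ is some integer independent of $n$.

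**(Sup)** From every live bond, the non-backtracking paths of length $L_0$ that end in a live bond have total weight at least 2.

**(Sub)** From every bond, the non-backtracking paths of length $L_0$ have total weight at most $1/2$.

### Results

**Theorem 1.** Under (T) and (Sup), the sequence $(\Gamma_n)$ is quantum ergodic. In particular, every sequence of expanders with degrees in $[3,D]$ that satisfies (T) is quantum ergodic.

**Theorem 2.** Under (S) and (Sub) there are $\kappa,C>0$ such that, for all large $n$, each $\psi_j$ can be assigned an edge $e_j$ with

$$\operatorname{Av}_j\ \sum_e e^{\kappa\operatorname{dist}(e,e_j)}\,\|\psi_j\|_{L^\infty(e)}\le C .$$

Thus, outside a set of indices of upper density $C/t$, we have $|\psi_j|\le t\,e^{-\kappa\operatorname{dist}(\cdot,e_j)}$, and the bound survives summation over the exponentially growing spheres.

The two conclusions exclude each other. Put $\mu_j(e)=\int_e|\psi_j|^2$. Taking for $\chi$ an independent random sign on each edge gives

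$$\operatorname{Av}_j\sum_e\big(\mu_j(e)-\ell_e/|\Gamma|\big)^2\le\operatorname{Var}(\Gamma).$$

In Theorem 2, at least half of the $j$ satisfy $\sum_e\mu_j(e)^{1/2}\le C'$, and hence $\max_e\mu_j(e)\ge C'^{-2}$. So $\liminf\operatorname{Var}(\Gamma_n)>0$.

**Corollary 3 (sharp transition).** Assume (T) and (S), and one of the following.

(a) Each $G_n$ covers a fixed finite graph $G_0$, and $\rho$ is the spectral radius of the matrix $w(d_{c^-})\mathbf 1_{b\to c}$ on the bonds of $G_0$.

(b) Each $G_n$ is a $d$-regular graph, $d\ge 3$, with $m$ pendant edges added at every vertex, and $\rho=(d-1)\,w(d+m)$.

If $\rho>1$, the sequence is quantum ergodic. If $\rho<1$, it is localized as in Theorem 2.

Numerically $w(9)\approx0.502$ and $w(10)\approx0.475$. So for cubic graphs the transition lies between six and seven pendant edges per vertex. These values are not used below. The case $\rho=1$ is not treated.

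**Corollary 4.** The criterion of [3] is false. There are Kirchhoff graphs with $V=0$, bounded degrees, rationally independent lengths in $[\ell_-,\ell_+]$ and $\inf_n\Delta_n>0$ that are not quantum ergodic.

The proofs borrow several ideas: the passage to random phases [17, 18], delocalization through rare resonances [12], the non-backtracking Markov chain of [10], and fractional moments [20]. There are two main new steps. One is a Liouville argument that needs no moment bounds (§4). The other carries the exact tree threshold over to graphs with cycles (§5).

## 2. Reduction to random phases

For $z=(z_e)$, define matrices indexed by bonds. Let $Z$ be diagonal with entries $z_b=z_{\bar b}=z_e$, and let $(Ja)_b=a_{\bar b}$. Let $\sigma=\bigoplus_v\sigma_v$, where $\sigma_v=\frac2{d_v}\mathbf 1\mathbf 1^T-1$ acts on the bonds leaving $v$. Put

$$U(z)=\sigma JZ .$$

The coordinate $a_b$ is the amplitude leaving $b^-$ along $b$. Unless stated otherwise, the $z_e$ are independent and uniform on the unit circle. Let $\varphi_1,\dots,\varphi_{2N}$ be an orthonormal eigenbasis of $U(z)$, with eigenvalues $\lambda_m$.

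The spectrum of $U(z)$ is almost surely simple. Otherwise its discriminant would vanish identically. Then, for every $\ell$, two analytic eigenvalue branches of $k\mapsto U(e^{ik\ell})$ would coincide. The branches rotate with speed at least $\min\ell_e$, so they would pass through 1 and give a multiple eigenvalue of the Kirchhoff Laplacian. But by Friedlander's theorem [19], that operator has simple spectrum for generic $\ell$ on every connected graph other than a circle.

For an eigenvalue $k_j^2>0$, let $a^j_b=\frac12\big(\psi_j+\psi_j'/(ik_j)\big)(b^-)$, with the derivative taken along $b$. Put $\hat a^j=a^j/\|a^j\|$. For fixed $\Gamma$, variation of constants gives, as $j\to\infty$,

$$\psi_j(x)=a^j_be^{ik_jx}+a^j_{\bar b}e^{ik_j(\ell_b-x)}+o(1)\ \text{ on }b,\qquad (1-U(e^{ik_j\ell}))a^j=o(1).\tag{2.1}$$

Consequently

$$\sum_b\ell_b\,\overline{a^i_b}\,a^j_b=\delta_{ij}+O(|k_i-k_j|)+o(1).\tag{2.2}$$

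**Lemma 5** (compare [17, 18]). Let $F\ge0$ be continuous on the unit sphere and invariant under scalar phases. Then

$$\operatorname{Av}_jF(\hat a^j)\le\frac{\ell_+}{\ell_-N}\,\mathbb E\sum_mF(\varphi_m).$$

*Proof.* Fix $\delta>0$, take $\epsilon\ll\delta$, and let $\Psi(k)=\sum_{|k_j-k|<\epsilon/2}F(\hat a^j)$. For large $k$, every $j$ in this sum satisfies $\|(1-U(z))\hat a^j\|\le\ell_+\epsilon$, where $z=e^{ik\ell}$. By (2.2) there are at most $2N$ such $j$.

Let $\mathcal O$ be the set of $z$ for which all eigenvalue gaps of $U(z)$ exceed $\delta$. For $z\in\mathcal O$, each such $\hat a^j$ is within $O(\epsilon/\delta)$ of the same eigenline, so by (2.2) there is at most one. Hence

$$\Psi(k)\le\sum_m\mathbf 1_{|\lambda_m-1|\le\ell_+\epsilon}\Big[\big(F(\varphi_m)+o_\epsilon(1)\big)\mathbf 1_{\mathcal O}+(2N\max F+1)\mathbf 1_{\mathcal O^c}\Big].$$

The right side is upper semicontinuous in $z$. By the Kronecker–Weyl theorem, its upper mean in $k$ is at most its expectation. Multiplying all $z_e$ by one phase rotates the eigenvalues and preserves the eigenvectors and $\mathcal O$. So in the expectation each first indicator may be replaced by $(1+o_\epsilon(1))\ell_+\epsilon/\pi$.

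Now divide by $\epsilon$ and use the Weyl law $j\sim|\Gamma|k_j/\pi$, with $|\Gamma|\ge N\ell_-$. Let $\epsilon\to0$ and then $\delta\to0$. ∎

We also need two facts from complex analysis.

**(K)** Let $A(\zeta)$ be a holomorphic matrix function on the disc with $A+A^*\ge0$ and $A(0)=1$. For $0<s<1$, each entry satisfies $\mathbb E|A_{xy}(\zeta)|^s\le C_s$, with $\zeta$ uniform on any circle $|\zeta|=r\le1$. This is Kolmogorov's inequality and polarization.

**(H)** Let $F=p/q$, where $p,q$ are polynomials and $q$ has no zeros in the open polydisc. Setting a variable to 0 does not increase the torus average $\mathbb E|F|^s$, for any $s>0$. Indeed, in that variable $\mathbb E\log|q|=\log|q(0)|$ and $\mathbb E\log|p|\ge\log|p(0)|$, and Jensen's inequality applies.

## 3. Scattering on trees

**Lemma 6.** Let $d\ge3$, let $X_1,\dots,X_{d-1}$ be independent standard Cauchy variables, and let

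$$\zeta_d=\log\frac{|1+iX_1|}{|1+i(X_1+\dots+X_{d-1})|}.$$

Then $\mathbb Ee^{\zeta_d}=w(d)\in[2/d,1]$. Under the tilted measure $e^{\zeta_d}\,d\mathbb P/w(d)$, the variable $\zeta_d$ is symmetric and atomless, with finite variance.

*Proof.* Let $g(x)=(1+x^2)^{-1/2}$, and let $p$ be the Cauchy density of scale $d-2$. Under $e^{\zeta_d}d\mathbb P$, the pair $(X_1,\sum X_i)$ has density $\pi^{-1}g(x)p(x-x')g(x')$. This is symmetric in $x$ and $x'$, which gives the symmetry of $\zeta_d$.

Since $\hat g(t)=2K_0(|t|)$ and $\hat p(t)=e^{-(d-2)|t|}$, Plancherel's theorem shows that the total mass is $w(d)\le\pi^{-1}\|g\|_2^2=1$. The tilted mean of $e^{-\zeta_d}$ is $1/w(d)$, so the variance is finite. Finally, $\mathbb E\log|1+i\lambda X_1|=\log(1+\lambda)$ for $\lambda>0$. Hence $\mathbb E\zeta_d=\log(2/d)$, and Jensen's inequality gives $w(d)\ge2/d$. ∎

In particular $(d-1)w(d)\ge4/3$. So leafless graphs satisfy (Sup), and the second sentence of Theorem 1 follows from the first. Also, $w(d)$ decreases to 0 as $d\to\infty$.

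The **forward tree** of $b$ is the tree of non-backtracking paths starting with $b$. In this section each of its edges has its own variable $z=\tau e^{i\theta}$, with independent uniform $\theta$ and a fixed $\tau\in[1/2,1]$.

Send a wave of unit amplitude from $b^-$ into $b$. Let $r_b$ be the amplitude arriving back at $b^-$, and let $t_{bc}$ be the amplitude leaving $c^-$ along a later bond $c$. For $\tau<1$ there is a unique $\ell^2$ solution, given by a Neumann series. We also use finite truncations, in which $r_c$ is prescribed on certain terminal bonds. A truncation is **open** if these values are 0.

Put $y_b=\frac{1-r_b}{1+r_b}$ and $T_b=1-|r_b|^2$, so that $\operatorname{Re}y_b=T_b/|1+r_b|^2$. Let $f_b$ be the value of the wave at $b^+$. Continuity and the Kirchhoff condition give

$$f_b=\frac{2z_b}{1+\sum_{b\to c}y_c},\qquad r_b=z_b^2\,\frac{1-\sum_{b\to c}y_c}{1+\sum_{b\to c}y_c},\qquad t_{bc}=\frac{f_b}{1+r_c}\quad(b\to c).\tag{3.1}$$

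The $t_{bc}$ multiply along paths. From (3.1),

$$T_b=\alpha_b+\sum_{b\to c}|t_{bc}|^2T_c,\qquad |t_{bc}|^2T_c=|f_b|^2\operatorname{Re}y_c\quad(b\to c).\tag{3.2}$$

Here $\alpha_b=(1-\tau^2)(1+|r_b|^2/\tau^2)\in[1-\tau^2,\,2(1-\tau^2)]$ is the flux absorbed on the first edge.

Each $r_c$ has a rotation-invariant law, so $\mathbb P(|1+r_c|<\eta)\le\eta$. For $b\to c$ we have $|t_{bc}|\ge\tau/(1+\sum_{b\to c'}|y_{c'}|)$. Therefore, for $c$ at any fixed depth $L$,

$$\mathbb P(|t_{bc}|<\eta)\to0\quad(\eta\to0),\tag{3.3}$$

uniformly in the tree and in $\tau$. The same holds conditionally on the moduli $|r_{c'}|$ at depth $L$.

**Lemma 7.** Take a finite truncation with $\tau=1$. Let $w_{bc}$ be the weight of the path $b=b_0\to\dots\to b_L=c$.

(i) If the terminal values are independent and uniform on the unit circle, the variables $\log|t_{b_{i-1}b_i}|$ are independent. The $i$-th has the law of $\zeta_d$ with $d=d_{b_i^-}$.

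(ii) If the truncation is open, then $\mathbb E|t_{bc}|^s\le w_{bc}^s$ for $0<s\le1$.

*Proof.* (i) All $r$ have modulus 1. Condition on the variables strictly beyond the successors $c'$ of $b_{i-1}$. This fixes the moduli of the later factors. The $r_{c'}$ remain independent and uniform, so $y_{c'}=iX_{c'}$ with independent Cauchy $X_{c'}$. By (3.1), $|t_{b_{i-1}b_i}|=|1+y_{b_i}|/|1+\sum y_{c'}|$.

(ii) By Cramer's rule, $t_{bc}$ is a rational function of the edge variables and terminal values, of the kind allowed in (H). So (i) gives $\mathbb E|t_{bc}|\le w_{bc}$. Now apply Jensen's inequality. ∎

**Proposition 8.** Assume (Sup). There is $\tau_0<1$ such that $\mathbb P(T_b<x)\to0$ as $x\to0$, uniformly in $n$, in live bonds $b$, and in $\tau\in[\tau_0,1)$.

*Proof. Step 1: many paths amplify the wave.* For $c$ at depth $L$, let $p_c=\mathbb P(|t_{bc}|>1)$ in the setting of Lemma 7(i). Under the tilted measure, $\log|t_{bc}|$ is symmetric with variance $O(L)$. It therefore lies in $(0,C\sqrt L]$ with probability at least $1/4$. This gives $p_c\ge\frac14w_{bc}e^{-C\sqrt L}$. By (Sup), we can fix a large multiple $L$ of $L_0$ such that $\sum_{c\text{ live}}p_c\ge4$ for every live $b$.

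*Step 2: a conditional bound.* Let $\delta=2D^{-L}$. Condition on the values $T_{c'}$ at depth $L$. The arguments of the $r_{c'}$ stay independent and uniform. We claim that there are $x_0\in(0,1)$ and $\tau_0<1$ such that, for $\tau\ge\tau_0$,

$$T_c>x_0\quad\Longrightarrow\quad\mathbb P\big(T_b>x_0\mid(T_{c'})\big)\ge p_c-\delta.\tag{3.4}$$

For almost all phases, $t_{bc}$ is continuous in $(\tau,(T_{c'}))$ at $(1,0)$. There are only finitely many trees of depth $L$. So there are $\epsilon>0$ and $\tau_0$ such that $|t_{bc}|>1$ with probability at least $p_c-\delta$, whenever all $T_{c'}\le\epsilon$ and $\tau\ge\tau_0$. As $T_b\ge|t_{bc}|^2T_c$, this proves (3.4) in that case, for any $x_0$.

If instead some $T_{c'}>\epsilon$, then $T_b\ge\epsilon|t_{bc'}|^2$. By (3.3), this exceeds a small enough $x_0$ with probability at least $1-\delta$.

*Step 3: induction.* Choose $q>0$ with $(1-q)^{D^L}\ge1/2$. We show that $\mathbb P(T_b>x_0)\ge q$ for every live $b$, in the open truncation at depth $jL$. For $j=0$ we have $T_b=1$.

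Suppose the claim holds for $j$. Using auxiliary randomness, choose independent events $E_c\subset\{T_c>x_0\}$ of probability exactly $q$, one for each live $c$ at depth $L$, independent of the arguments of the $r_{c'}$. Apply (3.4) on the disjoint events that only $E_c$ occurs:

$$\mathbb P(T_b>x_0)\ge q(1-q)^{D^L}\sum_{c\text{ live}}(p_c-\delta)\ge q .$$

Letting $j\to\infty$ gives $\mathbb P(T_b\ge x_0)\ge q$ on the infinite tree.

*Step 4.* Since $w\le1$, there are at least $2^j$ live bonds at depth $jL_0$. Their $T_c$ are independent, so

$$\mathbb P(T_b<x_0\eta^2)\le(1-q)^{2^j}+\sum_c\mathbb P(|t_{bc}|<\eta).$$

Take $j$ large, then $\eta$ small, and use (3.3). ∎

## 4. Proof of Theorem 1

Let $A=A^{(n)}$ be real functions on the edges with $|A|\le1$ and $\sum_eA_e=0$. View them as diagonal matrices on bonds. It suffices to prove, for every such sequence,

$$\frac1N\,\mathbb E\sum_m\langle\varphi_m,A\varphi_m\rangle^2\to0.\tag{4.1}$$

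Indeed, given $\chi$ with mean $\bar\chi$, take $A_e=(2\ell_+)^{-1}\int_e(\chi-\bar\chi)$. By (2.1) and the Riemann–Lebesgue lemma, $\int(\chi-\bar\chi)|\psi_j|^2=2\ell_+\langle a^j,Aa^j\rangle+o(1)$. Also $\|a^j\|^2\le1/\ell_-+o(1)$. So Lemma 5 applies.

**Geometry.** For large $n$, the expander $G$ is not a tree. Its **core** consists of the edges that are live in both directions, and $G$ is the core with finite trees attached. By (Sup), each live bond has at least two live continuations of length $L_0$. Hence the attached trees have depth at most $L_0$. For the same reason, every non-backtracking path in the core reaches a vertex of core degree at least 3 within $L_0$ steps.

**Set-up.** Fix $\tau<1$. Lift $A$ and the damped variables $\tau z_e$ to the universal cover of $G$. The quantities of §3 are then functions on the bonds of $G$. Let $h_b\in[-1,1]$ be the mean of $A$ with respect to the flux absorbed in the forward tree of $b$, so that

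$$T_bh_b=\alpha_bA_b+\sum_{b\to c}|t_{bc}|^2T_ch_c.\tag{4.2}$$

For fixed $\tau$, all these quantities are bounded and are uniform limits of functions of the phases within a bounded distance of $b$. By (T), their laws are asymptotically those of §3, for all but $o(N)$ bonds.

For a family of random variables $X_b$, indexed by bonds or by nearby pairs of bonds, put

$$\beta(K)=\limsup_{\tau\uparrow1}\limsup_{n\to\infty}\frac1N\sum_b\mathbb P(|X_b|>K).$$

Call the family **tight** if $\beta(K)\to0$ as $K\to\infty$. Write $X_b\approx0$ if $\beta(K)=0$ for all $K>0$. This property is preserved under multiplication by a tight family.

By §3, the families $y_b$ and $1/f_b$ are tight. By Proposition 8, so are $1/T_b$ and $1/\operatorname{Re}y_b$ on live bonds. On dead bonds, $T_b\approx0$ and $\operatorname{Re}y_b\approx0$. This holds because their forward trees have bounded size, and on a finite tree $|r_b|=1$ at $\tau=1$.

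**Step 1: $h$ is almost invariant along the core.** By (3.2) and (4.2),

$$|f_b|^2\sum_{b\to c}\operatorname{Re}y_c\,(h_c-h_b)=\alpha_b(h_b-A_b).$$

Hence

$$\sum_{b\to c}\operatorname{Re}y_c\,(h_c-h_b)\approx0.\tag{4.3}$$

Let $Y_v=\sum_{c^-=v}y_c$. Every vertex has a live outgoing bond, so $1/\operatorname{Re}Y_v$ is tight. For $b\to c$, define the conductance

$$g_{bc}=\frac{4\operatorname{Re}y_{\bar b}\operatorname{Re}y_c}{|Y_{b^+}|^2}=g_{\bar c\bar b}.$$

Then (4.3) gives $\sum_cg_{bc}(h_c-h_b)\approx0$.

Put $\pi_b=\sum_{b'\to b}g_{b'b}$, so that $\sum_{b\to c}g_{bc}=\pi_{\bar b}$. With $y'=Y_{b^-}-y_b$, formula (3.1) reads $\frac{1-y'}{1+y'}=r_{\bar b}/(\tau z_b)^2$. Therefore

$$\pi_b=\frac{4\operatorname{Re}y_b\operatorname{Re}y'}{|y_b+y'|^2}=\frac{(1-|r_b|^2)(1-\tau^{-4}|r_{\bar b}|^2)}{|1-\xi_b|^2}\le1,\qquad\xi_b=\xi_{\bar b}=\frac{r_br_{\bar b}}{(\tau z_b)^2}.$$

We have $|\xi_b|\le\min(|r_b|,|r_{\bar b}|)$, and one of $b,\bar b$ is live. So $1/(1-|\xi_b|)$ is tight. The numerators of $\pi_b$ and $\pi_{\bar b}$ differ by $O(1-\tau)$, and thus $\pi_b-\pi_{\bar b}\approx0$.

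Now use the identity

$$\sum_{b\to c}g_{bc}(h_c-h_b)^2=\sum_b(\pi_b-\pi_{\bar b})h_b^2-2\sum_bh_b\sum_{c:\,b\to c}g_{bc}(h_c-h_b).$$

The terms on the right are bounded and $\approx0$. The terms on the left are nonnegative, so they too are $\approx0$. For consecutive core bonds, $1/g_{bc}$ is tight. We conclude that $h_b\approx h_c$ for such bonds.

**Step 2: $h$ is almost constant.** At a vertex of core degree $k\ge3$, the relation $b\to c$ between incoming and outgoing core bonds forms $K_{k,k}$ minus a perfect matching. This graph is connected. So the values of $h$ on all these bonds are $\approx$ one another. Following the bounded chains between such vertices gives $h_b\approx h_{\bar b}$ throughout the core. Hence $h_b\approx h_c$ for any two core bonds that share a vertex.

For a live bond in an attached tree, (4.3) shows that $h_b$ is $\approx$ a convex combination of the values at its live successors. By induction, it is $\approx$ the core values at the root of that tree.

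Choose a live bond $b(v)$ leaving each vertex, and let $\mu$ be a median of $v\mapsto h_{b(v)}$. Expansion and the co-area formula give

$$\sum_v|h_{b(v)}-\mu|\le c_0^{-1}\sum_{v\sim v'}|h_{b(v)}-h_{b(v')}|.$$

So $h_b\approx\mu$ on live bonds. Including the dead bonds,

$$T_b(h_b-\mu)\approx0\quad\text{for all }b.\tag{4.4}$$

**Step 3: the resolvent.** Let $\tilde U$ be the undamped lift of $U$ to the cover, and let $\phi^b=(1-\tau\tilde U)^{-1}\delta_b$. On the forward tree of each bond $c$ leaving $b^-$, the function $\phi^b$ is $\phi^b(c)$ times the unit solution of §3. Hence

$$R_b:=(1-\tau^2)\sum_{c}|\phi^b(c)|^2(A_c-\mu)=\sum_{c^-=b^-}|\phi^b(c)|^2\,T_c(h_c-\mu).$$

The values $\phi^b(c)$ are tight by (K). So $R_b\approx0$ by (4.4).

Next, $|R_b|\le2m_b$, where $m_b=(1-\tau^2)\|\phi^b\|^2$. Summing the repeated reflections along $b$ gives $\phi^b(b)=1/(1-\xi_b)$. Therefore

$$m_b=\|\phi^b\|^2-\|\phi^b-\delta_b\|^2=2\operatorname{Re}\phi^b(b)-1=\frac{1-|\xi_b|^2}{|1-\xi_b|^2}.$$

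With independent phases on the cover, $\xi_b$ has a rotation-invariant law. Then $\mathbb E[m_b\mid|\xi_b|]=1$, and so

$$\mathbb E(m_b-K)_+\le\mathbb P(1-|\xi_b|<2/K).$$

By Proposition 8 and (T), the $m_b$ are uniformly integrable in our averaged sense. It follows that

$$\lim_{\tau\uparrow1}\limsup_n\frac1N\sum_b\mathbb E|R_b|=0.\tag{4.5}$$

Rotating all phases together shows that $\mathbb Em_b=1$. For fixed $\tau$, the $m_b$ are bounded and uniformly approximable by local functions. Since $\sum_bA_b=0$, Chebyshev's inequality gives

$$\frac1N\,\mathbb E\Big|\sum_bA_bm_b\Big|\to0\quad(n\to\infty).\tag{4.6}$$

**Step 4: conclusion.** The function $\operatorname{Re}\frac{1-\tau^2}{1-\tau^2\lambda}$ is positive on the unit circle and equals 1 at $\lambda=1$. Expanding in the eigenbasis gives

$$\sum_m\langle\varphi_m,A\varphi_m\rangle^2\le(1-\tau^2)\sum_{k\ge0}\tau^{2k}\operatorname{tr}(AU^{-k}AU^k)=(1-\tau^2)\sum_{k\ge0}\tau^{2k}\sum_{b,c}A_bA_c|(U^k)_{cb}|^2 .$$

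For fixed $\tau$, (T) lets us replace $U$ by $\tilde U$ at a cost $o(N)$. Rotating all phases together gives $\mathbb E|\phi^b(c)|^2=\sum_k\tau^{2k}\,\mathbb E|(\tilde U^k)_{cb}|^2$. So the expectation of the right side is

$$\mathbb E\sum_bA_b(R_b+\mu m_b)+o(N).$$

Since $|\mu|\le 1$, (4.5) and (4.6) imply (4.1). ∎

## 5. Proof of Theorem 2

By (Sub), we can fix $0<s<s'<1$ and $\vartheta<1$ such that, from any bond,

$$\sum_{\text{non-backtracking paths of length }k}(\text{weight})^s\le C\vartheta^k.\tag{5.1}$$

Since $(d-1)w(d)>1$ for $d\ge3$, (Sub) also implies:

**(L)** Every bond starts a non-backtracking path of at most $L_0$ edges that ends at a leaf.

### 5.1 Linear algebra

Write $z_e=\omega_b\omega_{\bar b}$ with independent uniform phases $\omega_b$, and let $\Omega=\operatorname{diag}(\omega_b)$. Call the bonds leaving $v$ the **ports** of $v$. Their phases are the variables of $v$. Put

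$$S=\Omega\sigma\Omega=\bigoplus_vS_v=-\Omega^2+uu^T,\qquad P=\det(J-S),\qquad\mathcal G=(J-S)^{-1}.$$

The column $u_v$ of $u$ has entries $\sqrt{2/d_v}\,\omega_b$ on the ports of $v$, and zeros elsewhere. Note that $\Omega U\Omega^{-1}=SJ$. All inverses below exist almost surely, because they exist at $\omega=0$.

Let $O$ be the set of ports of some set of edges, and let $I$ be its complement. The scattering matrix with these edges cut open is

$$S^{[O]}=S_{OO}+S_{OI}\big((J-S)_{II}\big)^{-1}S_{IO}.$$

Schur's formulas give

$$P=\det(J-S)_{II}\,\det(J-S^{[O]}),\qquad\mathcal G_{OO}=(J-S^{[O]})^{-1}.\tag{5.2}$$

For any contraction $S$, the matrix $S^{[O]}$ is a contraction. Indeed, if $x_I=((J-S)_{II})^{-1}S_{IO}x_O$, then $Sx=(S^{[O]}x_O,\,Jx_I)$.

Define the vertex matrix $M=1-u^T(J+\Omega^2)^{-1}u$. Its nonzero entries are

$$M_{vv}=\frac1{d_v}\sum_{e\ni v}\frac{1+z_e^2}{1-z_e^2},\qquad M_{vv'}=-\frac2{\sqrt{d_vd_{v'}}}\,\frac{z_e}{1-z_e^2}\quad(e=vv').$$

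Let $M_O$ denote $M$ with $z_e=0$ on the cut edges. Woodbury's identity gives

$$M^{-1}=1+u^T\mathcal Gu,\qquad S^{[O]}=(-\Omega^2+uM_O^{-1}u^T)_{OO}.\tag{5.3}$$

Before normalization by the degrees, each edge contributes to $M$ a normal $2\times2$ matrix with eigenvalues $(1\pm z_e)/(1\mp z_e)$. So $M+M^*>0$ on the open polydisc, and $M(0)=1$. Thus (K) and (H) apply to the entries of $M^{-1}$ and $M_O^{-1}$.

### 5.2 Minors of the Green function

Each $z_e$ enters $U$ with rank two, so the usual rank-one averaging is not available for exponents near 1. We replace it by an induction that starts at a leaf.

**Lemma 9.** Let $\Lambda$ be a set of vertices, each connected component of which contains a leaf of $G$. Let $O$ be the set of ports of the edges meeting $\Lambda$. Every square submatrix $\mathcal G'$ of $\mathcal G_{OO}$ satisfies

$$\mathbb E_\Lambda|\det\mathcal G'|^{s'}\le C^{|\Lambda|}.$$

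Here $\mathbb E_\Lambda$ integrates only the variables of $\Lambda$, and $C=C(s',D)$.

*Proof.* List $\Lambda$ as $v_1,\dots,v_k$, so that each vertex is a leaf or is adjacent to an earlier one. Let $P_i$ be $P$ with $S_{v_1},\dots,S_{v_i}$ replaced by 0. When all $k$ are replaced, $JS^{[O]}$ is nilpotent. So (5.2) gives $|\det(J-S^{[O]})|=|P/P_k|$. By Jacobi's formula for the minors of an inverse,

$$|\det\mathcal G'|\le2^{|O|}\,|P_k/P|.$$

It now suffices to show that $\mathbb E_v|P_{i-1}/P_i|^{-s'}\le C$ for $v=v_i$, and to integrate in the order $v_1,v_2,\dots$.

By (5.2) applied to the edges at $v$, we have $P_{i-1}/P_i=\det(1-QS_v)$. Here $Q$ is a contraction on the ports of $v$ that does not depend on the variables of $v$. Let $C_1=\sup_{|c|\le1}\mathbb E|1+c\,\omega^2|^{-s'}<\infty$. If $v$ is a leaf, then $S_v=\omega^2$ and the bound is $C_1$.

Otherwise, the row and column of $Q$ at a port leading to an earlier vertex vanish. With $Q'=\Omega Q\Omega$ and $d=d_v$,

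$$\det(1-QS_v)=\det(1+Q')\Big(1-\frac2d\,\mathbf 1^T(1+Q')^{-1}Q'\,\mathbf 1\Big).$$

For a contraction, $\operatorname{Re}\langle x,(1+Q')^{-1}Q'x\rangle\le\|x\|^2/2$. Only $d-1$ coordinates of $\mathbf 1$ contribute. So the last factor has real part at least $1/d$.

Finally, $\det(1+Q')=\det(1+Q\Omega^2)$ is affine in each $\omega_b^2$, has no zeros in the open polydisc, and equals 1 at the origin. Integrating one variable at a time gives $\mathbb E_v|\det(1+Q')|^{-s'}\le C_1^d$. ∎

### 5.3 The path expansion

Let $\gamma=(v_0,\dots,v_k)$ be a self-avoiding path. Write $|\gamma|=k$ and $w_\gamma=\prod_{0<i<k}w(d_{v_i})$. Let $M^\gamma$ be $M$ with the rows and columns of $\gamma$ deleted. For a vertex $y\notin\gamma$, put

$$W_\gamma=\prod_{i=1}^k(-M_{v_{i-1}v_i})\,\frac{\det M^\gamma}{\det M},\qquad Y_{\gamma y}=-\sum_{v\notin\gamma}M_{v_kv}(M^\gamma)^{-1}_{vy}.$$

For $x\ne y$ we have $M^{-1}_{xy}=W_{(x)}Y_{(x)y}$. Iterating this identity gives, for any $k_0$ and any $x,y$,

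$$M^{-1}_{xy}=\sum_{\gamma:\,x\text{ to }y,\ |\gamma|\le k_0}W_\gamma+\sum_{\gamma\text{ from }x,\ |\gamma|=k_0,\ y\notin\gamma}W_\gamma Y_{\gamma y}.\tag{5.4}$$

Let $S^\gamma=S-\sum_{v\in\gamma}u_vu_v^T$, which imposes Dirichlet conditions at the vertices of $\gamma$. Then $\det M^\gamma/\det M=\det(J-S^\gamma)/P$. In $J-S^\gamma$, each edge of $\gamma$ is a separate $2\times2$ block with determinant $z_e^2-1$. These factors cancel the poles of the $M_{v_{i-1}v_i}$.

Let $\tilde S$ be $S^\gamma$ with its entries on the ports of these edges set to 0, and let $\tilde P=\det(J-\tilde S)$. We obtain

$$|W_\gamma|=\frac{\sqrt{d_{v_0}d_{v_k}}}2\,\prod_{i=0}^k\frac2{d_{v_i}}\ \Big|\frac{\tilde P}P\Big|.\tag{5.5}$$

By Woodbury's identity, $Y_{\gamma y}=u_{v_k}^T(J-S^\gamma)^{-1}u_y=u_{v_k}^T(J-\tilde S)^{-1}u_y$. Hence

$$\tilde P\,Y_{\gamma y}=\tilde P-\det(J-\tilde S-u_yu_{v_k}^T).$$

So every term of (5.4) is bounded by $D$ times a sum of at most two quantities of the form

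$$\mathcal W=\prod_{i=0}^k\frac2{d_{v_i}}\ \Big|\frac{\det(J-\tilde S-\Xi)}P\Big|,\qquad\Xi\in\{0,\ u_yu_{v_k}^T\}.$$

**Proposition 10.** For each $\epsilon>0$ there is $C_\epsilon$ with the following property. For each $K$, all large $n$, all $y$, and all $\gamma$ with $k=|\gamma|\le K\log N$,

$$\mathbb E\,\mathcal W^s\le C_\epsilon e^{\epsilon k}\,w_\gamma^s .$$

*Proof.* We will choose a large $L$, then a large $R$, then a small $\eta$. Put $R'=R+L_0+2$.

*Step 1: blocks.* The $R'$-neighbourhood of $\gamma$ induces a connected graph with at most $D^{R'+1}(k+1)$ vertices. Choose a spanning tree $\mathsf T$ of it that contains $\gamma$. Call $v_i$ **crowded** if it lies within distance $R'$ of $y$, or of an endpoint of an induced edge outside $\mathsf T$. By (S), for large $n$ there are at most $C_R(1+\eta k)$ crowded vertices. The $R'$-ball around an uncrowded vertex contains only edges of $\mathsf T$.

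Between consecutive indices divisible by $L+1$ lie segments of $L$ vertices of $\gamma$. Each segment with no crowded vertex defines a **block** $B$. It consists of the vertices reachable from the segment by at most $R$ edges of $\mathsf T$ that are not edges of $\gamma$. The blocks are disjoint induced subtrees of $G$. The number of vertices of $\gamma$ in no block is at most

$$m_0=k/L+L+1+LC_R(1+\eta k).$$

The ports leading out of a block are its two **end ports**, on $\gamma$, and its **side ports**, at depth $R$.

Let $\mathcal F$ be any set of blocks. We claim:

$(*)$ Each of the following vertices is joined to a leaf by a path of at most $L_0$ edges that avoids the blocks of $\mathcal F$: the vertex $y$, the vertices of $\gamma$ outside these blocks, and the far endpoints of their side ports.

For $y$ this follows from (L), since $y$ is at distance more than $L_0$ from every block. For a vertex of $\gamma$ that is not a leaf, apply (L) to a bond leaving it off $\gamma$. For a side port, apply (L) to that port. If the resulting path entered a block, it would lie in the $R'$-ball of an uncrowded vertex. It would then be a non-backtracking path in $\mathsf T$ moving away from $\gamma$, and such a path cannot enter a block of $\mathcal F$. This proves $(*)$.

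*Step 2: one block.* Let $P_B$ and $\tilde P_B$ be the determinants of $J-S$ and $J-\tilde S$ on the ports of the internal edges of $B$. Let $S_B$ and $\tilde S_B$ be the corresponding scattering matrices on the ports leading out of $B$. Put $\Delta_B=S_B-\tilde S_B$. All of these depend only on the variables of $B$.

Let $M_B$ be the vertex matrix of $B$ with its outgoing edges cut, and let $t_B$ be the entry of $S_B$ between the two end ports. As $B$ is a tree, the path expansion of $M_B^{-1}$ between the ends of the segment has a single term. So (5.3), (5.5) and Lemma 7(ii) give

$$|t_B|=\prod_{v\in B\cap\gamma}\frac2{d_v}\ \Big|\frac{\tilde P_B}{P_B}\Big|,\qquad\mathbb E|t_B|^s\le w_B^s,\qquad w_B:=\prod_{v\in B\cap\gamma}w(d_v).\tag{5.6}$$

Call $B$ **good** if $\sum_{p,q}|(\Delta_B)_{pq}|^{s'}\le5$, and **bad** otherwise. We claim that, for fixed $L$, the probability that $B$ is bad tends to 0 uniformly as $R\to\infty$.

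The four entries between end ports have modulus at most 1, since $\tilde S_B$ vanishes there. For the other entries, (5.3) and block inversion of $M_B$ give

$$(\Delta_B)_{pq}=\sum_{v,v'\in B\cap\gamma}H_{pv}\,(M_B^{-1})_{vv'}\,H_{qv'}.$$

For an end port $p$, $H_{pv}=u_{pv}$. For a side port $p$, $H_{pv}$ is the outgoing amplitude at $p$ when the value $\sqrt{2/d_v}$ is prescribed at $v$ and the value 0 on the rest of the segment. It vanishes unless $p$ lies in a branch that starts with a bond $c$ leaving $v$. In that case

$$|H_{pv}|=\sqrt{2/d_v}\;\frac{|t_{cp}|}{|1+r_c|},$$

computed in that open branch.

By Lemma 7(ii) and (5.1), $\mathbb E\sum_p|t_{cp}|^{s'}\le C\vartheta^R$. The at most $DL$ variables $1/|1+r_c|$ are bounded in probability, uniformly in $R$. By (K), so are the $L^2$ entries $(M_B^{-1})_{vv'}$. Hence the sum of $|(\Delta_B)_{pq}|^{s'}$ over pairs containing a side port tends to 0 in probability. This proves the claim.

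*Step 3: decoupling.* Consider the event $E_{\mathcal F}$ that the set of good blocks is exactly $\mathcal F$. Eliminate the internal edges of these blocks from both determinants in $\mathcal W$. By (5.2) and (5.6),

$$\mathcal W\le4\prod_{B\in\mathcal F}|t_B|\cdot|\det(1+\Delta\mathcal G)|.$$

Here $\mathcal G$ is restricted to the remaining ports. The matrix $\Delta$ is the direct sum of the $\Delta_B$, $B\in\mathcal F$, and of the restriction of $S-\tilde S-\Xi$ to the other vertices. Let $m\ge\max(1,|\mathcal F|)$ be the number of vertices of $\gamma$ outside the blocks of $\mathcal F$. The last summand of $\Delta$ has at most $2D^2m$ nonzero entries, in fixed positions, each of modulus at most 4.

Let $\bar\Delta$ be the matrix of moduli of the entries of $\Delta$, with those last entries replaced by 4. It depends only on the variables $\omega_{\mathcal F}$ of the blocks of $\mathcal F$. Expand

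$$\det(1+\Delta\mathcal G)=\sum_{|I|=|I'|}\det\Delta_{II'}\,\det\mathcal G_{I'I}.$$

By $(*)$, each contributing minor $\det\mathcal G_{I'I}$ is covered by Lemma 9, with a set $\Lambda$ that avoids the blocks of $\mathcal F$ and has $|\Lambda|\le2(L_0+1)|I|$. Bound the minors of $\Delta$ by permanents of $\bar\Delta$, and use the subadditivity of $x\mapsto x^{s'}$. When all blocks of $\mathcal F$ are good, this yields

$$\mathbb E\big[|\det(1+\Delta\mathcal G)|^{s'}\,\big|\,\omega_{\mathcal F}\big]\le\prod_p\Big(1+C\sum_q\bar\Delta_{pq}^{\,s'}\Big)\le C_2^{\,m}.$$

The constant $C_2\ge1$ **does not depend on $L$ or $R$**.

Let $\nu$ be the number of blocks outside $\mathcal F$, so that $m\le m_0+L\nu$. The events that these blocks are bad are independent of each other and of $\omega_{\mathcal F}$. Put $\delta=\sup_B\mathbb P(B\text{ bad})^{1-s/s'}$. The conditional Hölder inequality and (5.6) give

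$$\mathbb E[\mathcal W^s;E_{\mathcal F}]\le4\,C_2^{m_0}\,(C_2^L\delta)^\nu\prod_{B\in\mathcal F}w_B^s .$$

By Step 2, choose $R$ so that $C_2^L\delta\le w(D)^L$. Then $C_2^L\delta\le w_B^s$ for every block. Summing over $\mathcal F$,

$$\mathbb E\,\mathcal W^s\le4\,C_2^{m_0}\prod_B(2w_B^s)\le4\,\big(2C_2/w(D)\big)^{m_0}\,w_\gamma^s .$$

Take $L$ so that $L^{-1}\log(2C_2/w(D))\le\epsilon/2$. Then take $R$ as above, and $\eta$ with $LC_R\eta\le1/L$. This proves the proposition. ∎

Choose $\kappa>0$ with $e^{2\kappa}\vartheta<1$, and take $\epsilon=\kappa$ and $k_0=\lfloor K\log N\rfloor$. By (5.1), (5.4) and Proposition 10,

$$\sum_ye^{\kappa\operatorname{dist}(x,y)}\,\mathbb E|M^{-1}_{xy}|^s\le C\sum_{k\ge0}(e^{2\kappa}\vartheta)^k+CNe^{\kappa\operatorname{diam}G}(e^\kappa\vartheta)^{k_0}\le C.\tag{5.7}$$

The last inequality holds for a large fixed $K$, because expanders have diameter $O(\log N)$.

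### 5.4 From the Green function to eigenfunctions

Write $a_e=(a_b,a_{\bar b})$. Fix edges $e\ne e'$, and let $O$ be their four ports. The contraction $\Sigma=\Omega^{-1}S^{[O]}\Omega^{-1}$ depends only on the variables $z$ of the other edges. By (5.3) and (H),

$$\mathbb E\|\Sigma_{e'e}\|^s\le C\sum_{x\in e,\ y\in e'}\mathbb E|M^{-1}_{xy}|^s .$$

If $U(z)a=a$, then $a_{e'}=z_e\Sigma_{e'e}Ja_e+z_{e'}\Sigma_{e'e'}Ja_{e'}$. Hence $\|a_{e'}\|\le\Phi(z)\|a_e\|$, where

$$\Phi(z)=\|(1-z_{e'}\Sigma_{e'e'}J)^{-1}\|\,\|\Sigma_{e'e}\|.$$

We set $\Phi=\infty$ where an inverse fails to exist. The function $\Phi$ does not depend on $z_e$. By (K) in the variable $z_{e'}$, we have $\mathbb E\Phi^s\le C\,\mathbb E\|\Sigma_{e'e}\|^s$.

For $k\ge1$ and $b$ on $e$, every monomial of $(U^k)_{bb}$ contains $z_e$. So the average over $z_e$ of the spectral measure $\sum_m\|(\varphi_m)_e\|^2\delta_{\lambda_m}$ is twice the uniform probability measure on the circle. Since $U(\bar\lambda_mz)\varphi_m=\varphi_m$, we obtain

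$$\mathbb E\sum_m\|(\varphi_m)_e\|^{2-s}\|(\varphi_m)_{e'}\|^s\le\mathbb E\sum_m\|(\varphi_m)_e\|^2\,\Phi(\bar\lambda_mz)^s=2\,\mathbb E\Phi^s .$$

Define

$$F(a)=\sum_{e,e'}e^{\kappa\operatorname{dist}(e,e')}\|a_e\|^{2-s}\|a_{e'}\|^s .$$

The preceding bounds and (5.7) give $\mathbb E\sum_mF(\varphi_m)\le CN$. By Lemma 5, $\operatorname{Av}_jF(\hat a^j)\le C$.

For a unit vector, $\sum_e\|a_e\|^{2-s}\ge1$ and $\|a_{e'}\|\le\|a_{e'}\|^s$. So for each $j$ there is an edge $e_j$ with

$$\sum_ee^{\kappa\operatorname{dist}(e,e_j)}\|\hat a^j_e\|\le F(\hat a^j).$$

Finally, (2.1) and (2.2) give $\|\psi_j\|_{L^\infty(e)}\le\sqrt{2/\ell_-}\,\|\hat a^j_e\|+o(1)$ as $j\to\infty$. This proves Theorem 2. ∎

## 6. Proofs of the corollaries

*Corollary 3.* In case (b), both path sums from a live bond are comparable to $\rho^L$, and dead bonds have no successors.

In case (a), the path sums on $G_n$ equal those on $G_0$. So $\rho<1$ gives (Sub). Suppose $\rho>1$. Only core bonds lie on closed non-backtracking paths, so $\rho$ is the spectral radius of the matrix restricted to the core of $G_0$. Since $w\le1$, the core is not a cycle. Its non-backtracking matrix is therefore irreducible. Every live bond leads into the core. By the Perron–Frobenius theorem, the live path sums are at least $c\rho^L$, which gives (Sup). ∎

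*Corollary 4.* Take cubic expanders satisfying (S), and add $m$ pendant edges at every vertex, with $m$ fixed so that $2w(3+m)<1$. The new graphs are expanders and satisfy (S) and (Sub). By Theorem 2 and the remark after it, they are not quantum ergodic, even for observables equal to $\pm1$ on each edge.

The classical chain of [3] is the doubly stochastic matrix $\mathsf M_{cb}=|U_{cb}|^2$. Its gap $\Delta$ is the minimum of $|1-\lambda|$ over its eigenvalues on $\mathbf 1^\perp$. Since no vertex has degree 2, $\mathsf M_{cb}\ge D^{-2}$ whenever $c^-=b^+$. Expansion and Cheeger's inequality then give, for $f\perp\mathbf 1$,

$$\operatorname{Re}\langle f,(1-\mathsf M)f\rangle=\tfrac12\sum_{b,c}\mathsf M_{cb}|f_b-f_c|^2\ge c_1\|f\|^2,$$

with $c_1>0$ independent of $n$. Hence $\Delta_n\ge c_1$. ∎
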